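\documentclass[12pt]{amsart}
\usepackage{amssymb,times}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Vt}{\widetilde{V}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[A short proof of Smith's theorems]{A short proof of Smith's theorems on
$2^{\infty}$-Selmer groups and $2^{\infty}$-class groups}
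\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Smith's distribution laws for the $2^\infty$-class groups of imaginary quadratic fields and for the $2^\infty$-Selmer groups of the quadratic twists of an elliptic curve $E/\QQ$ with full rational $2$-torsion and no rational cyclic subgroup of order four. The main device is a random lift of Frobenius elements to a free pro-$2$ group. The proof also shows that only $O(N/(\log\log N)^{1/8})$ of the twists $E^{(d)}$ with $1\le d\le N$ have rank at least two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The congruent numbers are the positive integers that occur as areas of rational right triangles. Smith showed in 2017 that they are rare in the classes $1$, $2$, and $3$ mod $8$ \cite{Smi17}. This paper gives a short route to his work, and it yields the following bound.

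\begin{thm*}
The number of squarefree congruent numbers $d\le N$ with $d\equiv 1,2,3 \pmod 8$ is $O(N/(\log\log N)^{1/8})$.
\end{thm*}

Behind this statement is a distribution law for Selmer groups, which has a companion for class groups. One set of notation serves for both.

\begin{defn*}
Let $d$ be a squarefree positive integer and let $k\ge1$. On the \emph{Selmer side}, we fix an elliptic curve $E/\QQ$ with full rational $2$-torsion and no rational cyclic subgroup of order four, and put
\[
\rk_1(d)=\dim\Sel^2E^{(d)}-2,\qquad \rk_k(d)=\dim 2^{k-1}\Sel^{2^k}E^{(d)}\quad(k\ge2).
\]
On the \emph{class side}, we put
\[
\rk_k(d)=\dim 2^{k}\big(\Cl\QQ(\sqrt{-d})[2^{k+1}]\big).
\]
On either side, $R_N(n_1,\dots,n_m)$ counts the squarefree $d\le N$ with $\rk_k(d)=n_k$ for all $k\le m$. Let $P^{\mathrm{Mat}}(j\,|\,n)$ be the proportion of $n\times n$ matrices over $\FF_2$ with nullity $j$, and let $P^{\mathrm{Alt}}(j\,|\,n)$ be the same proportion among alternating matrices.
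\end{defn*}

\begin{thm}[Smith]\label{thm:Sel}
On the Selmer side, let $m\ge1$, and let $n_1\ge\dots\ge n_{m+1}\ge0$ be integers of the same parity. Then
\[
\lim_{N\to\infty}\frac{R_N(n_1,\dots,n_{m+1})}{R_N(n_1,\dots,n_m)}=P^{\mathrm{Alt}}(n_{m+1}\,|\,n_m).
\]
\end{thm}

\begin{thm}[Smith]\label{thm:Cl}
On the class side, let $m\ge1$, and let $n_1\ge\dots\ge n_{m+1}\ge0$ be integers. Then
\[
\lim_{N\to\infty}\frac{R_N(n_1,\dots,n_{m+1})}{R_N(n_1,\dots,n_m)}=P^{\mathrm{Mat}}(n_{m+1}\,|\,n_m).
\]
\end{thm}

These are Theorems 1.1 and 1.4 of \cite{Smi17}. We prove both with an error term that is uniform in $m$ (Theorem \ref{thm:explicit}), and we obtain the following consequence.

\begin{cor}\label{cor:corank}
For $E$ as above, the number of positive integers $d\le N$ for which $\Sel^{2^\infty}E^{(d)}$ has corank at least two is $O(N/(\log\log N)^{1/8})$.
\end{cor}

The saving in \cite{Smi17} is a power of the fifth iterated logarithm of $N$. In Smith's later treatment \cite{Smi22} it is $\exp(-c\sqrt{\log\log\log N})$.

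The passage from $\rk_m$ to $\rk_{m+1}$ is controlled by a pairing, and the task is to show that this pairing is equidistributed. Smith's insight is to vary $m+2$ prime factors of $d$. Under suitable conditions, the sum of the pairing over a cube of twists is a Frobenius symbol in the field of a \emph{governing expansion}. These expansions exist only for special cubes. Much of the proof goes into finding enough such cubes and recovering equidistribution from them. In \cite{Smi17}, this takes additive-restrictive systems, Ramsey theory, and unusually large gaps between prime factors. The papers \cite{Smi22} are far more general, and they instead use a regridding argument, a combinatorial theory of grids, and a large sieve over number fields. See \cite{Smi25} for the extension of the corank statement to all elliptic curves over $\QQ$. We do not address these generalizations.

Our proof never selects cubes. We write Frobenius elements as words in inertia generators, and we describe the pairings by the Fox derivatives of these words. The derivatives depend on choices, but they are defined for every $d$. The $m$th pairing then depends on one bit involving all $m+2$ primes, and otherwise on data that each omit a prime. Chebotarev's theorem makes randomly chosen words equidistributed in small quotients of the \emph{free} group, whether or not these are quotients of the Galois group. By the Cauchy--Schwarz inequality, the one bit is therefore nearly independent of all the other data. This step, Proposition \ref{prop:fox}, is the main new ingredient.

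Many of the other ingredients have precedents. The reduction to pairings, the use of boxes, and the choice of $m+2$ indices with prescribed ramification are Smith's. Fox derivatives of Frobenius words are the basis of Morishita's arithmetic Milnor invariants, which he applied to class groups \cite{Mor}. The closest antecedent of our algebra is the recent paper of Xu on cubic twists \cite[Section 2]{Xu}. It builds a matrix from words in a free pro-$3$ group and contains analogues of our Lemmas \ref{lem:lift} and \ref{lem:formula}. Xu varies the exponents of a fixed set of primes, and in an appendix applies repeated Cauchy--Schwarz to the pairings in an auxiliary family. The case $m=1$ of Proposition \ref{prop:fox} is akin to the trilinear sieve of Koymans and Smith \cite{KS}. The wreath products in its proof are the groups attached to governing expansions; see Koymans and Pagano \cite{KP}. Lemma \ref{lem:count} adapts a count of Swinnerton-Dyer \cite{SD}, and we remove the exceptional modulus much as Kane does \cite{Kane}.

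Section \ref{sec:alg} compares the pairings of two twists. Section \ref{sec:box} divides the integers into boxes. Section \ref{sec:Leg} shows that suitable variable indices usually exist, Section \ref{sec:fox} chooses the words, and Section \ref{sec:proofs} combines these steps. No result about the distribution of higher ranks is quoted. The known distribution of $\rk_1$ \cite{Kane,FK} is used only at the end, to see that the denominators in Theorems \ref{thm:Sel} and \ref{thm:Cl} are $\gg N$.

\section{Algebraic tools}\label{sec:alg}

The following notation is used throughout.
\begin{itemize}
\item $S$ consists of $2$, $\infty$, and, on the Selmer side, the bad primes of $E$. A squarefree positive integer factors as $d_0d$, with $d_0$ a product of primes of $S$ and $d$ prime to $S$. We fix one of the finitely many $d_0$ and regard the ranks as functions of $d>1$. On the Selmer side, we replace $E$ by $E^{(d_0)}$, keeping $S$. On the class side, we put $K=\QQ(\sqrt{-d_0d})$.
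\item We write $d=p_1\cdots p_r$ with $p_1<\dots<p_r$. We put $[r]=\{1,\dots,r\}$ and $J=S\sqcup[r]$, with $p_j=j$ for $j\in S$.
\item $\chi_n\colon G_\QQ\to\FF_2$ is the character of $\QQ(\sqrt n)$, and $\chi_\infty=\chi_{-1}$.
\item On the Selmer side, $W=E[2^\infty]$ with its Galois action $\rho$. On the class side, $W=\QQ_2/\Z_2$ and $\rho=(-1)^{\chi_{-d_0}}$. In both cases $\rho\equiv1\bmod 2$. The module $W_d$ is $W$ with the action $\rho_d=(-1)^{\chi_d}\rho$.
\item $\langle\ ,\ \rangle\colon W[2]\times W[2]\to\FF_2$ is the Weil pairing on the Selmer side and multiplication in $\FF_2$ on the class side.
\item For each place $\ell$ we choose a decomposition group $G_\ell$ and an element $\sigma_\ell$ of its inertia group. For odd $\ell$, it generates tame inertia, and we also choose a Frobenius element $\tau_\ell\in G_\ell$. The element $\sigma_\infty$ is complex conjugation, and $\sigma_2$ fixes $\sqrt{-1}$ and moves $\sqrt2$.
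\item The Legendre symbols of $d$ are $s_{ij}=\chi_{p_j}(\tau_{p_i})$, for $i\in[r]$ and $j\in J$.
\end{itemize}

The $\sigma_\ell$ are dual to the basis $(\chi_\ell)$ of $\Hom(G_\QQ,\FF_2)$. By the Burnside basis theorem, they generate every finite $2$-group quotient of $G_\QQ$.

\subsection{Cocycles and pairings}
A continuous cocycle $\psi\colon G_\QQ\to W_d$ takes values in some $W[2^k]$. It factors through a finite $2$-group, namely the image of $(\psi,\rho_d)$ in the affine group of $W[2^k]$. We say $\psi$ is \emph{supported on $d$} if $\psi(\sigma_\ell)=0$ for every $\ell\notin S$ not dividing $d$. It is then unramified at these $\ell$, and it is determined by its \emph{coordinates}
\[
\psi_j=\psi(\sigma_{p_j})\qquad(j\in J).
\]

On the Selmer side, let $Z(d)$ be the group of cocycles with class in $\Sel^{2^\infty}E^{(d)}$. On the class side, identify $\Cl^\vee=\Hom(\Cl K,W)$ with the group of unramified characters of $G_K$, and let $Z(d)$ be the group of cocycles whose restriction to $G_K$ lies in $2\Cl^\vee$. Every $\phi\in\Cl^\vee$ extends to the cocycle $g\sigma_\infty^i\mapsto\phi(g)$, because conjugation inverts ideal classes. Since $H^1(\{\pm1\},W)=W/2W=0$, the cocycles vanishing on $G_K$ are exactly the coboundaries. The same is true locally at a ramified prime.

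On either side, $\psi$ lies in $Z(d)$ if and only if
\begin{enumerate}
\item[(i)] $\psi$ is supported on $d$;
\item[(ii)] $\psi$ is a coboundary on $G_{p_i}$ for every $i\in[r]$; and
\item[(iii)] for $\ell\in S$, the restriction $\psi|_{G_\ell}$ satisfies a condition that depends only on the square class of $d$ in $\QQ_\ell$.
\end{enumerate}
On the Selmer side, this is the usual description of the Kummer conditions, since $E^{(d)}(\QQ_p)\otimes\QQ_2/\Z_2=0$ for odd $p$. On the class side, $2\Cl^\vee$ is the annihilator of $\Cl K[2]$, and genus theory says that $\Cl K[2]$ is generated by the ramified primes.

For $i\in[r]$, put
\begin{equation}\label{eq:delta}
\delta_i(\psi)=\psi(\tau_{p_i})+\frac{\rho_d(\tau_{p_i})-1}{2}\,\psi_i .
\end{equation}
As $\sigma_{p_i}$ acts by $-1$, the coboundary $\partial u$ of $u\in W$ has $(\partial u)_i=-2u$ and $\delta_i(\partial u)=0$. Choosing $u$ with $-2u=\psi_i$, we get
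\begin{equation}\label{eq:local}
(\psi-\partial u)(\sigma_{p_i})=0,\qquad(\psi-\partial u)(\tau_{p_i})=\delta_i(\psi).
\end{equation}
These two elements generate the image of $G_{p_i}$ in any $2$-group. So (ii) says that $\delta_i(\psi)=0$ for all $i$.

The coordinate $\psi_r$ maps the coboundaries isomorphically onto $W$. Hence $Z(d)\cong W\oplus Z^0(d)$, where $Z^0(d)$ is cut out by $\psi_r=0$, and $Z^0(d)$ is isomorphic to $\Sel^{2^\infty}E^{(d)}$ or to $2\Cl^\vee$. Using coordinates, define
\[
V_k=V_k(d)=2^{k-1}\big(Z^0(d)[2^k]\big)\subseteq W[2]^J.
\]
Then $\dim V_k=\rk_k(d)$. On the Selmer side, this follows from
\[
\Sel^{2^k}E^{(d)}=Z(d)[2^k]\big/\partial\big(W[2^k]\big)\cong(\Z/2\Z)^2\oplus Z^0(d)[2^k].
\]

We next define spaces $\Vt_k\subseteq W[2]^J$ and pairings $B_k\colon V_k\times\Vt_k\to\FF_2$. On the Selmer side, $\Vt_k=V_k$ and $B_k(2^{k-1}\eta,w)=\langle\eta,w\rangle_{CT}$, the Cassels--Tate pairing.

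On the class side, consider the $w\in\FF_2^J$ that have $w_r=0$ and are supported on the finite primes ramifying in $K$. Let $\mathfrak b_w$ be the ideal of norm $\prod p_j^{w_j}$. The only relation among the ramified primes in $\Cl K[2]$ comes from $(\sqrt{-d_0d})$, so $w\mapsto\mathfrak b_w$ identifies these vectors with $\Cl K[2]$. Let $\Vt_k$ correspond to $\Cl K[2]\cap2^k\Cl K$. If $v|_{G_K}=2^k\phi$ with $\phi\in\Cl^\vee$, put $B_k(v,w)=\phi(\mathfrak b_w)$.

The Cassels--Tate pairing on $\Sel^{2^\infty}$ is alternating, and its kernel is the maximal divisible subgroup \cite{Cas}. The pairing of $\Cl^\vee$ with $\Cl K[2^\infty]$ is perfect. In both cases the annihilator of the $2^n$-torsion is the group of multiples of $2^n$. Moving powers of $2$ across the pairing therefore shows that $B_k$ is well defined, that its left and right kernels are $V_{k+1}$ and $\Vt_{k+1}$, and that it is alternating on the Selmer side.

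\begin{lem}\label{lem:lift}
Let $\eta\in Z(d)$, and let $u\in W^J$ satisfy $2u_j=\eta_j$ for all $j$. Then there is a cocycle $\psi$ supported on $d$ with coordinates $u$ and with $2\psi=\eta$.
\end{lem}
\begin{proof}
The class of $\eta$ is divisible by $2$ in $H^1(G_\QQ,W_d)$. On the class side, this follows from the definition of $Z(d)$. On the Selmer side, the obstruction lies in $H^2(G_\QQ,E[2])\cong\mathrm{Br}(\QQ)[2]^2$. It vanishes locally because the Kummer images are divisible, so it vanishes globally. Coboundaries are divisible, so $\eta=2\psi$ for some cocycle $\psi$. Only finitely many $\psi(\sigma_\ell)$ differ from the desired values, and each difference $t_\ell$ lies in $W[2]$. Add the homomorphism $\sum_\ell\chi_\ell t_\ell$ to $\psi$.
\end{proof}

A \emph{$k$-lift} of $v\in V_k$ is a cocycle $\psi$ supported on $d$ with $2\psi\in Z(d)$ and $2^k\psi=v$. On the class side, we also require that $\psi$ vanish on the inertia group of $G_K\cap G_2$. Such lifts exist, by Lemma \ref{lem:lift} on the Selmer side and by extending $\phi$ and adding a coboundary on the class side.

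\begin{lem}\label{lem:formula}
If $\psi$ is a $k$-lift of $v$ and $w\in\Vt_k$, then
\[
B_k(v,w)=\sum_{\ell\in S}\beta_\ell+\sum_{i\in[r]}\langle\delta_i(\psi),w_i\rangle .
\]
Here $\beta_\ell$ depends only on the square class of $d$ in $\QQ_\ell$, on $\psi|_{G_\ell}$, and on $w|_{G_\ell}$ (Selmer side) or $w_\ell$ (class side).
\end{lem}
\begin{proof}
We have $2\delta_i(\psi)=0$. By \eqref{eq:local}, the restriction of $\psi-\partial u$ to $G_{p_i}$ is the unramified homomorphism to $W[2]$ sending Frobenius to $\delta_i(\psi)$.

On the class side, it follows that $\phi=\psi|_{G_K}$ is unramified and takes the value $\delta_i(\psi)$ at the prime over $p_i$. Now sum over the primes dividing $\mathfrak b_w$.

On the Selmer side, choose local Kummer cocycles $\kappa_\ell$ with $2\kappa_\ell=2\psi|_{G_\ell}$. Since $\psi$ is a global cocycle, the definition of the Cassels--Tate pairing (\cite[I.6]{Milne}, \cite{MS}) reads
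\[
\langle2\psi,w\rangle_{CT}=\sum_\ell\inv_\ell\big((\psi-\kappa_\ell)\cup w\big).
\]
At $p_i$, take $\kappa_{p_i}=\partial u$. The formula for the tame Hilbert symbol gives the term $\langle\delta_i(\psi),w_i\rangle$. At the other places outside $S$, take $\kappa_\ell=\psi|_{G_\ell}$.
\end{proof}

\subsection{Fox derivatives}
Fix a large $N$, and suppose $d\le N$. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\QQ$ unramified at the primes above $2N$. Let $F$ be the free pro-$2$ group on the symbols $\sigma_\ell$, for $\ell\le2N$ and $\ell=\infty$. It surjects onto $G$. Choose lifts $y_p\in F$ of the $\tau_p$. Also choose a finite set $\Omega\subset F$ containing lifts of topological generators of the image of $G_\ell$ in $G$, for each $\ell\in S$. Everything in this section is valid for all such choices.

The \emph{Fox derivative} $D_\ell\colon F\to\Z_2[[G]]$ is the continuous cocycle sending $\sigma_\ell$ to $1$ and the other generators to $0$. A continuous function $f$ from $G$ to $\Z_2$ or $\End W$ extends linearly to $\Z_2[[G]]$, and we write $D_\ell(g;f)$ for its value at $D_\ell(g)$. This is linear in $f$ and continuous in $g$. On positive words, which are dense in $F$, it is given by
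\begin{equation}\label{eq:word}
D_\ell(\sigma_{\ell_1}\cdots\sigma_{\ell_n};f)=\sum_{t\,:\,\ell_t=\ell}f(\sigma_{\ell_1}\cdots\sigma_{\ell_{t-1}}).
\end{equation}
If $\psi$ is supported on $d$, the cocycle identity gives
\begin{equation}\label{eq:eval}
\psi(g)=\sum_{j\in J}D_{p_j}(g;\rho_d)\,\psi_j\qquad(g\in F).
\end{equation}
Put $g_i=y_{p_i}$ for $i\in[r]$ and $g_i=i$ for $i\in\Omega$. We define a matrix over $\End W$ by
\[
M_{ij}(d)=D_{p_j}(g_i;\rho_d)\qquad(i\in\Omega\sqcup[r],\ j\in J).
\]

Fix $m\ge1$. The \emph{type} of $d$ is the list of all the $s_{ij}$ and all the $\rho(\tau_{p_i})\bmod2^{m+2}$. It determines each $\rho_d(\tau_{p_i})\bmod 2^{m+2}$. By quadratic reciprocity, it also determines the square class of each $p_i$ at each place of $S$. On the class side it determines $\Vt_1$, since the principal genus theorem says that
\begin{equation}\label{eq:genus}
w\in\Vt_1\iff\Big(\prod_jp_j^{w_j},\,-d_0d\Big)_\ell=1\ \text{ for all }\ell .
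\end{equation}

\begin{prop}\label{prop:compare}
Let $d$ and $d'$ have $r$ prime factors and the same type. Suppose $M(d')-M(d)=2^m\Delta$, where the rows of $\Delta$ indexed by $\Omega$ are zero mod $2$. Then $d$ and $d'$ have the same spaces $V_k$ and $\Vt_k$ for $k\le m$, and their pairings satisfy
\[
B'_m(v,w)-B_m(v,w)=\sum_{i\in[r]}\sum_{j\in J}\langle\Delta_{ij}v_j,w_i\rangle .
\]
\end{prop}
\begin{proof}
Call $\psi$ and $\psi'$ \emph{twins} if they are supported on $d$ and $d'$ respectively, are killed by $2^{m+1}$, and have the same coordinates. By \eqref{eq:delta} and \eqref{eq:eval}, twins agree on $G_\ell$ for $\ell\in S$ and satisfy
\begin{equation}\label{eq:twins}
\delta_i(\psi')-\delta_i(\psi)=\sum_j\Delta_{ij}\,2^m\psi_j .
\end{equation}
So a twin of an element of $Z(d)[2^m]$ lies in $Z(d')$.

We claim that $\psi$ has a twin whenever it is supported on $d$ and $2\psi\in Z(d)[2^m]$. This is clear for $\psi=0$. Otherwise $2\psi$ has a twin by induction on the order of $\psi$. That twin lies in $Z(d')$, and Lemma \ref{lem:lift} applied to it gives a twin of $\psi$. By symmetry, $Z(d)[2^m]$ and $Z(d')[2^m]$ consist of the same coordinate vectors. Thus the spaces $V_k$ agree for $k\le m$.

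For $k\le m$, the twin of a $k$-lift of $v$ is again a $k$-lift of $v$. Suppose the spaces $\Vt_k$ agree, as they do for $k=1$, and compute both pairings by Lemma \ref{lem:formula}. The terms $\beta_\ell$ cancel. If $k<m$, then \eqref{eq:twins} vanishes, so $B'_k=B_k$ and the spaces $\Vt_{k+1}$ agree. If $k=m$, then $2^m\psi=v$, and \eqref{eq:twins} gives the stated formula.
\end{proof}

\section{Boxes of integers}\label{sec:box}

From now on, $N$ is sufficiently large and implicit constants depend at most on $E$. Put
\[
L=\log\log N,\qquad Y=e^{\sqrt L}.
\]
We will often use that $Y$ exceeds any fixed power of $L$.

By Page's theorem \cite[Chapter 14]{Dav}, there is an absolute $c>0$ such that at most one real primitive character of conductor $q\le e^{Y^4}$ has a real zero $\beta>1-cY^{-4}$. If it exists, let $p^*$ be the largest prime factor of $q$; otherwise, ignore all mentions of $p^*$. The classical bound $1-\beta\gg1/q$ gives $q\gg Y^4$. Since $q\le4\prod_{p\le p^*}p$, we get $p^*\gg\sqrt L$.

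Cover $(e^Y,N]$ by consecutive intervals $(t,(1+L^{-2})t]$, starting at $t=e^Y$. Discard $p^*$ and the primes of $S$. A \emph{block} is either a single remaining prime $p\le e^Y$ or the set of remaining primes in one of these intervals. By the prime number theorem with its classical error term, a block of the second kind has $\gg t/(L^2\log t)$ elements, and in particular at least $\sqrt t$. Call it \emph{medium} if its interval lies in $(e^Y,e^{Y^2}]$, and \emph{large} if $t\ge e^{Y^{10}}$.

\begin{defn*}
A \emph{box} is a product $X=X_1\times\dots\times X_r$ of distinct blocks in increasing order, viewed as a set of integers $d=p_1\cdots p_r$. An index $i\in[r]$ is medium or large if $X_i$ is. The box is \emph{good} if its elements are at most $N$, if $r\le2L$, and if $[r]$ contains at least $\frac12\sqrt L$ medium indices, at least $\frac12L$ large indices, and at most $20\sqrt L$ indices that are not large.
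\end{defn*}

\begin{lem}\label{lem:boxes}
The good boxes are disjoint, and they contain all but $O(N/\sqrt L)$ of the squarefree $d\le N$ prime to $S$.
\end{lem}
\begin{proof}
Disjointness is clear. There are $O(N/\sqrt L)$ multiples of $p^*$. The number of $d$ with two prime factors in one interval $I$ is at most $N\sum_I(\sum_{p\in I}1/p)^2\ll N/L$. The sums of $1/p$ over the medium blocks, the blocks that are not large, and all blocks are $\sqrt L$, $10\sqrt L$, and $L$, each up to $O(1)$. The Tur\'an--Kubilius inequality thus gives the conditions on indices with $O(N/\sqrt L)$ exceptions. Finally, if $r\le 2L$ and the box of $d$ has an element above $N$, then $d>N(1+L^{-2})^{-2L}$. This excludes $O(N/L)$ further integers.
\end{proof}

\begin{lem}\label{lem:cheb}
Let $\mathcal K/\QQ$ be Galois of degree at most $Y$. Suppose it ramifies at no more than $3L$ primes, all at most $e^{Y^2}$ and different from $p^*$. Let $f\colon\Gal(\mathcal K/\QQ)\to[-1,1]$ be a class function of mean zero. Then the mean of $f(\Frob q)$ over any large block has absolute value at most $e^{-Y^2}$.
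\end{lem}
\begin{proof}
Let $n>1$ be the degree and $\mathfrak d$ the absolute discriminant. By \cite[Proposition 6]{Serre},
\[
\log\mathfrak d\le n\log n+n\sum_{p\mid\mathfrak d}\log p\le Y^4.
\]
The effective Chebotarev theorem \cite[Theorem 1.3]{LO} applies when $\log x\ge10n(\log\mathfrak d)^2$, and so when $x\ge e^{Y^{10}}$. It says that the number of primes up to $x$ with Frobenius class $C$ is
\[
\frac{|C|}{n}\mathrm{Li}(x)+O\Big(x^\beta+x\exp\big(-c'\sqrt{(\log x)/n}\big)\Big).
\]
Here $c'>0$ is absolute, and $\beta$ is the exceptional zero of $\zeta_{\mathcal K}$, if there is one. This zero is real and simple, so it is a zero of the zeta function of a quadratic subfield \cite[Theorem 3]{Stark}. That subfield is unramified at $p^*$, so $\beta\le1-cY^{-4}$. The error is therefore $O(xe^{-Y^4})$. Apply this at both ends of the interval, sum against $f$, and divide by the size of the block.
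\end{proof}

\section{Equidistribution of Legendre symbols}\label{sec:Leg}

Fix a good box $X$. For $d\in X$, put $A(d)=\Hom(V_1,E[2])$ on the Selmer side and $A(d)=\Hom(V_1,\FF_2)\oplus\Hom(\Vt_1,\FF_2)$ on the class side. Taking $j$th coordinates defines an element $\pi_j\in A(d)$.

\begin{defn*}
We call $d$ \emph{generic} if each element of $A(d)$ equals $\pi_i$ for at least $\log L$ medium indices $i$ and for at least one large index $i$.
\end{defn*}

\begin{prop}\label{prop:generic}
All but $O(L^{-1/8}|X|)$ elements of $X$ are generic.
\end{prop}

We first replace most of the Legendre symbols by coin flips. Order $J$ with $S$ first. The symbols $s_{ij}$ with $j<i$ determine those with $j>i$, through the reciprocity law $s_{ij}+s_{ji}=s_{i\infty}s_{j\infty}$. In the \emph{model}, we draw $d$ uniformly from $X$ and then replace the $s_{ij}$ with $i$ large and $j<i$ by independent uniform bits.

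\begin{lem}\label{lem:model}
The distribution of $(s_{ij})_{j<i}$ on $X$ is within $e^{-Y/10}$ of the model in total variation.
\end{lem}
\begin{proof}
There are $O(L^2)$ symbols. By Fourier inversion, it suffices to bound the mean over $X$ of a product of distinct signs $(-1)^{s_{i'j}}$, $j<i'$, by $e^{-Y/9}$ whenever some large index $i$ occurs in the product.

Suppose first that some factor joins $i$ to an index $j$ whose block comes from an interval. Fix all primes except $p_i$ and $p_j$. The product has the form $\alpha(p_i)\beta(p_j)\big(\frac{p_i}{p_j}\big)$ with $|\alpha|,|\beta|\le1$. The large sieve gives
\[
\sum_{p,q\ge Z,\ pq\le T}\alpha(p)\beta(q)\Big(\frac pq\Big)\ll Z^{-1/8}\,T\log T
\]
for sums over primes \cite[Lemma 15]{Kane}. Taking $Z=e^Y$, we find that the mean is $O(L^4(\log N)^3e^{-Y/8})$, which is small enough.

Otherwise, as a function of $p_i$, the product is $\pm\big(\frac{n}{p_i}\big)$. Here $n$ is a nonempty product of distinct factors taken from $-1$, the primes of $S$, and the prime factors of $d$ up to $e^Y$. Apply Lemma \ref{lem:cheb} to $\QQ(\sqrt n)$.
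\end{proof}

Let $A\neq0$ be an $\FF_2$-vector space with $|A|\le L^{1/4}$. Let $\Gamma_j$, $j\in J$, be endomorphisms of $A$ with $\Gamma_j=1$ for $j\in[r]$. We consider the equations
\begin{equation}\label{eq:system}
\sum_{j\in J\setminus\{i\}}s_{ij}\,(z_j+\Gamma_jz_i)=0\qquad(i\in[r])
\end{equation}
in $z\in A^J$. Call $z$ \emph{spanning} if $z_r=0$ and no proper subspace of $A$ stable under all the $\Gamma_j$ contains all the $z_j$.

\begin{lem}\label{lem:count}
Let $\mathcal Z$ be a set of spanning vectors. The number of solutions of \eqref{eq:system} in $\mathcal Z$, averaged over $X$, is at most $|\mathcal Z|\cdot|A|^{\dim A+1-r}+O(e^{-L/10})$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:model}, we may work in the model. Given $z\in\mathcal Z$, let $U$ be the span of the $z_i$ with $i$ large. Let $I$ consist of $r$ together with large indices whose $z_i$ form a basis of $U$.

Condition on all symbols except those joining $I$ to $[r]\setminus I$. The $s_{ij}$ with $i\notin I$ and $j\in I$ are then independent and uniform, and each appears in only one of the equations indexed outside $I$. If $z_i\in U$, the vectors $z_j+z_i$ with $j\in I$ span $U$. Hence the equations with $i\notin I$ and $z_i\in U$ hold independently, each with probability at most $1/|U|$. The vectors with $U=A$ therefore contribute at most $|\mathcal Z|\cdot|A|^{\dim A+1-r}$.

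Now suppose $U\ne A$, and let $J_0\supseteq S$ be the set of indices in $J$ that are not large. Call $u\in U$ \emph{neutral} if $z_j+\Gamma_ju\in U$ for all $j\in J_0$. If every $u$ were neutral, then $U$ would be stable and contain all the $z_j$, which is excluded. Neutrality is an affine condition, so at most half of $U$ is neutral. For large $i\notin I$, the $i$th equation requires
\[
\sum_{j\in J_0}s_{ij}(z_j+\Gamma_jz_i)\in U .
\]
These events are independent, and they depend only on symbols that we conditioned on above. Each has probability at most $\frac12$ unless $z_i$ is neutral. So $z$ is a solution with probability at most $\prod_i\nu(z_i)/|U|$, where $i$ runs over the large indices outside $I$, and $\nu$ is $1$ on neutral elements and $\frac12$ on the others.

Summing over the $z_i\in U$ at these indices gives at most $(3/4)^{L/2-\dim A-1}$. There are $\exp(O(\sqrt L\log L))$ choices for $I$ and $(z_j)_{j\in I\cup J_0}$. The total is $O(e^{-L/10})$.
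\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
The map $g\mapsto\frac12(\rho_d(g)-1)\bmod2$ is a homomorphism from $G_\QQ$ to $\End W[2]$. It equals $\sum_j\chi_{p_j}\Gamma_j$, where $\Gamma_j$ is its value at $\sigma_{p_j}$. The $\Gamma_j$ do not depend on $d\in X$, and $\Gamma_j=1$ for $j\in[r]$. Likewise, $v\in V_1$ is the homomorphism $\sum_j\chi_{p_j}v_j$. So the equations $\delta_i(v)=0$ are \eqref{eq:system} with $A=W[2]$.

On the Selmer side, we claim that the $\Gamma_j$ generate the algebra $\End E[2]$. If they preserved the line through $t\neq0$, then any $u$ with $2u=t$ would have $\rho(g)u\in\{u,u+t\}=\{\pm u\}$ for all $g$. This would give a rational cyclic subgroup of order four. Moreover, $\Gamma_\infty$ is an idempotent of rank one, since $\rho(\sigma_\infty)$ is an involution of determinant $-1$. In a suitable basis, the algebra thus contains both diagonal matrix units. It preserves neither axis, so it contains the other two matrix units as well.

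On the class side, $\Gamma_\infty=1$. Apply \eqref{eq:genus} at $p_i$, after multiplying the first entry by $(d_0d)^{w_i}$, which does not change the Hilbert symbol. We find that each $w\in\Vt_1$ also solves \eqref{eq:system}, but with $\Gamma_\infty$ replaced by $0$.

On both sides, every nonzero element of $V_1$ is a spanning solution for $A=W[2]$. By Lemma \ref{lem:count}, the mean of $|V_1|$ is $O(1)$. We may therefore discard the $d$ with $|V_1|>L^{1/8}$. If $V_1=0$, then $d$ is generic.

Suppose then that $\dim V_1=n$ with $2\le2^n\le L^{1/8}$. A choice of bases identifies $A(d)$ with $A=E[2]^n$ or $A=\FF_2^n\oplus\FF_2^n$. The vector $z=(\pi_j)_j$ solves \eqref{eq:system}, with the $\Gamma_j$ acting on each summand as above. On the Selmer side, the stable subspaces of $A$ have the form $E[2]\otimes U_0$. On the class side, $\Gamma_\infty$ is the projection to the first summand, so they have the form $U_1\oplus U_2$. In either case, a proper stable subspace containing every $\pi_j$ would give a linear relation among the vectors of a basis. So $z$ is spanning.

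Split the medium indices into $\lceil\log L\rceil$ groups of size at least $L^{2/5}$, and let the large indices other than $r$ form one more group. If $d$ is not generic, then $z$ omits some value on some group. Among the vectors with $z_r=0$, the proportion that do so is at most
\[
(\log L+2)\,|A|\,(1-1/|A|)^{L^{2/5}}\le\exp(-L^{1/10}).
\]
By Lemma \ref{lem:count}, the proportion of such $d$ is at most $|A|^{|S|+\dim A}\exp(-L^{1/10})+O(e^{-L/10})$. The sum of this over $n$ is $O(1/L)$.
\end{proof}

\section{Equidistribution of Fox derivatives}\label{sec:fox}

We now regard the $\chi_p$ as functions with values in $\{0,1\}\subset\Z_2$. For distinct primes $q_0,\dots,q_m$ and $g\in F$, put
\[
\phi(q_0,\dots,q_m;g)=D_{q_0}(g;\chi_{q_1}\cdots\chi_{q_m})\bmod2 .
\]
A subset of $X_0\times\dots\times X_{m+1}$ is a \emph{cylinder intersection} if it has the form $C_0\cap\dots\cap C_{m+1}$, where membership in $C_i$ does not depend on the $i$th coordinate.

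\begin{prop}\label{prop:fox}
The choices in Section \ref{sec:alg} can be made so that the following holds. Let $2\le2^m\le\sqrt L$, let $X_0,\dots,X_m$ be distinct medium blocks, and let $X_{m+1}$ be a large block. Then every cylinder intersection $C$ in their product satisfies
\[
\bigg|\sum_{(q_0,\dots,q_m,q)\in C}(-1)^{\phi(q_0,\dots,q_m;\,y_q)}\bigg|\le e^{-Y/L}\prod_{i=0}^{m+1}|X_i|.
\]
\end{prop}
\begin{proof}
\emph{Step 1: Cauchy--Schwarz.} Let $\mu$ be the left side divided by $\prod|X_i|$. Apply the Cauchy--Schwarz inequality once for each variable. The $i$th application duplicates the $i$th variable and removes the factors coming from $C_i$. The result is the standard box norm inequality \cite{BNS,Gow}:
\begin{equation}\label{eq:box}
\mu^{2^{m+2}}\le\EE_{\mathbf q}\Big(\EE_{q\in X_{m+1}}(-1)^{\Phi_{\mathbf q}(y_q)}\Big)^2 .
\end{equation}
Here $\mathbf q=(q_i^0,q_i^1)_{0\le i\le m}$ runs over $\prod_{i\le m}X_i^2$, and
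\[
\Phi_{\mathbf q}(g)=\sum_{\omega\in\{0,1\}^{m+1}}\phi(q_0^{\omega_0},\dots,q_m^{\omega_m};g).
\]
Call $\mathbf q$ \emph{proper} if $q_i^0\ne q_i^1$ for all $i$. The proportion of improper $\mathbf q$ is at most $(m+1)e^{-Y/2}$. We will arrange that
\begin{equation}\label{eq:goal}
\big|\EE_{q\in X_{m+1}}(-1)^{\Phi_{\mathbf q}(y_q)}\big|\le e^{-Y}
\end{equation}
for all proper $\mathbf q$. Then \eqref{eq:box} gives $\mu^{4\sqrt L}\le e^{-Y/3}$, and the proposition follows.

\emph{Step 2: A finite quotient of the free group.} Let $F_0$ be the free pro-$2$ group on $\sigma_\infty$ and the $\sigma_\ell$ with $\ell\le e^{Y^2}$. We view it as the quotient of $F$ that kills the other generators. Let
\[
H=\FF_2[\FF_2^m]\rtimes\FF_2^m,
\]
where $\FF_2^m$ acts on its group ring by translation. Then $|H|=2^{2^m+m}\le Y$. For proper $\mathbf q$, define $\theta\colon F_0\to H$ as follows. Send the generators at $q_0^0$ and $q_0^1$ to $[0]\in\FF_2[\FF_2^m]$. For $1\le i\le m$, send the generators at $q_i^0$ and $q_i^1$ to the $i$th basis vector of $\FF_2^m$. Send the other generators to the identity. This homomorphism is surjective.

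The $\FF_2^m$-component of $\theta(g)$ is $x(g)=(\chi_{q_i^0}(g)+\chi_{q_i^1}(g))_{1\le i\le m}$. If $g$ is a word, its $\FF_2[\FF_2^m]$-component is the sum of $[x(g')]$ over the initial segments $g'$ that are followed by the generator at $q_0^0$ or $q_0^1$. By \eqref{eq:word} and continuity, $\Phi_{\mathbf q}(g)$ is the coefficient of $[(1,\dots,1)]$ in this component. Hence
\[
(-1)^{\Phi_{\mathbf q}}=f\circ\theta,\quad\text{where } f\colon H\to\{\pm1\}\text{ has mean zero.}
\]

\emph{Step 3: Random lifts.} Fix the groups $G_\ell$ and the elements $\sigma_\ell$, $\tau_\ell$ at all places outside the large blocks. Let $G_0$ be the maximal quotient of $G$ unramified at the primes above $e^{Y^2}$. We now have a surjection $F_0\to G_0$; call its kernel $R$. For each $q$ in a large block, lift a Frobenius element at $q$ to $F_0$, conjugate it by a Haar-random element of $F_0$, and multiply it by a Haar-random element of $R$. Call the result $\bar y_q$. All these random choices are independent.

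Fix a proper $\mathbf q$. The group $H/\theta(R)$ is a quotient of $G_0$. It defines a field that ramifies at no finite primes other than $2$ and the $q_i^0,q_i^1$. The element $\theta(\bar y_q)$ is uniformly distributed on the preimage in $H$ of the Frobenius class of $q$ in this field. So the expectation of $f(\theta(\bar y_q))$ is the value at $\Frob q$ of a class function that is bounded by $1$ and has mean zero.

By Lemma \ref{lem:cheb}, the average of $f(\theta(\bar y_q))$ over a large block has expectation at most $e^{-Y^2}$ in absolute value. Its variance is at most the reciprocal of the size of the block, and so at most $e^{-Y^9}$. By Chebyshev's inequality, it exceeds $e^{-Y}$ in absolute value with probability at most $e^{-Y^8}$. There are at most $e^{Y^3}$ choices of $m$ and $\mathbf q$. Treating the large blocks one at a time, we can thus fix the $\bar y_q$ so that all these averages are at most $e^{-Y}$ in absolute value.

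Finally, conjugate $(G_q,\sigma_q,\tau_q)$ so that $\tau_q$ and $\bar y_q$ have the same image in $G_0$. This completes the definition of $F\to G$. The kernel of $F\to F_0$ maps onto the kernel of $G\to G_0$, since each is the closed normal subgroup generated by the $\sigma_p$ with $p>e^{Y^2}$. So some $y_q\in F$ lifts both $\tau_q$ and $\bar y_q$. These lifts satisfy \eqref{eq:goal}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Write $P$ for $P^{\mathrm{Alt}}$ on the Selmer side and for $P^{\mathrm{Mat}}$ on the class side. The explicit form of our result is as follows.

\begin{thm}\label{thm:explicit}
For all $m\ge1$ and $N\ge3$,
\[
\sum_{n_1,\dots,n_{m+1}}\big|R_N(n_1,\dots,n_{m+1})-P(n_{m+1}\,|\,n_m)\,R_N(n_1,\dots,n_m)\big|\ll\frac{N}{(\log\log N)^{1/8}}.
\]
The implicit constant depends only on $E$, and is absolute on the class side.
\end{thm}

We deduce it from a statement about one box. The \emph{history} of $d$ is the sequence $(V_k,\Vt_k)_{k\le m}$ of subspaces of $W[2]^J$. Within a good box, it determines whether $d$ is generic.

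\begin{prop}\label{prop:main}
Let $X$ be a good box, and suppose $2\le 2^m\le\sqrt L$. Let $X_h$ be the set of $d\in X$ with a given generic history $h$. Let $\mathcal B$ be the space of bilinear forms on $V_m\times\Vt_m$, taken to be alternating on the Selmer side. Then every nonzero linear map $\lambda\colon\mathcal B\to\FF_2$ satisfies
\[
\bigg|\sum_{d\in X_h}(-1)^{\lambda(B_m(d))}\bigg|\le e^{-\sqrt Y}|X|.
\]
\end{prop}

\begin{proof}[Proof that Proposition \ref{prop:main} implies Theorem \ref{thm:explicit}]
It suffices to treat one $d_0$, with $N/d_0$ renamed as $N$. By Lemma \ref{lem:boxes} and Proposition \ref{prop:generic}, we may count only the generic elements of good boxes, at a cost of $O(NL^{-1/8})$. Let $m_0$ be the largest integer with $2^{m_0}\le\sqrt L$.

Suppose $m\le m_0$. By Fourier inversion, each form in $\mathcal B$ equals $B_m(d)$ for $|X_h|/|\mathcal B|+O(e^{-\sqrt Y}|X|)$ elements $d$ of $X_h$. The nullity of $B_m(d)$ is $\rk_{m+1}(d)$. A box has at most $e^{L^3}$ pairs consisting of a history and a form. So the sum in the theorem, taken for our restricted counts, is at most $N/L$.

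To handle larger $m$, we show that the ranks have usually stabilized by step $m_0$. Put $\gamma(n)=(2^n-1)(2^n-2)$ on the Selmer side and $\gamma(n)=2^n-1$ on the class side. Two given independent vectors lie in the kernel of a random alternating $n\times n$ matrix with probability $2^{3-2n}$. A given nonzero vector lies in the kernel of a random $n\times n$ matrix with probability $2^{-n}$. Hence
\[
\sum_jP(j\,|\,n)\gamma(j)\le\min\big(8,\tfrac12\gamma(n)\big).
\]
Whatever its initial law, a Markov chain with transition probabilities $P$ therefore has $\gamma\ne0$ at step $m_0$ with probability $O(2^{-m_0})$. Adding the errors from the steps $m<m_0$ and restoring the discarded integers, we get
\begin{equation}\label{eq:absorb}
\#\{d\le N:\gamma(\rk_{m_0}(d))\ne0\}\ll 2^{-m_0}N+m_0N/L+NL^{-1/8}\ll NL^{-1/8}.
\end{equation}
If $n=\rk_{m_0}(d)$ has $\gamma(n)=0$, then all later ranks equal $n$, and $P(n\,|\,n)=1$. Such $d$ contribute nothing to the differences in the theorem when $m>m_0$.
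\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We use the choices of Proposition \ref{prop:fox}. The space $\mathcal B$ is spanned by the forms
\[
\beta(v,w)=\begin{cases}f(v)\tilde f(w)+\tilde f(v)f(w)&\text{on the Selmer side,}\\ f(v)\tilde f(w)&\text{on the class side,}\end{cases}
\]
where $f$ and $\tilde f$ are linear functionals on $V_1$ and $\Vt_1$. Choose them so that $\lambda(\beta)=1$. Let $e_1,e_2$ be a basis of $E[2]$. By genericity, there are a medium index $a$, a large index $b$, and a set $T$ of $m$ further medium indices such that, for all $v\in V_1$ and $w\in\Vt_1$,
\begin{itemize}
\item $v_i=w_i=0$ for $i\in T$;
\item on the Selmer side, $v_a=f(v)e_1$ and $v_b=\tilde f(v)e_2$;
\item on the class side, $v_a=f(v)$, $w_b=\tilde f(w)$, and $v_b=w_a=0$.
\end{itemize}
Put $Q=T\cup\{a,b\}$. Fix the primes at the indices outside $Q$, let $d_1$ be their product, and let the other $m+2$ primes vary. Since $\rho_d=\rho_{d_1}\prod_{l\in Q}(1-2\chi_{p_l})$, we have
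\begin{equation}\label{eq:expand}
M_{ij}(d)\equiv\sum_{I\subseteq Q,\ |I|\le m}(-2)^{|I|}\,D_{p_j}\Big(g_i;\ \rho_{d_1}\prod_{l\in I}\chi_{p_l}\Big)\pmod{2^{m+1}}.
\end{equation}
The term indexed by $(i,j,I)$ depends only on the variable primes with indices in $I\cup\{i,j\}$. Call it a \emph{top term} if this set contains $Q$. In that case, $i$ and $j$ are distinct elements of $Q$, and $I=Q\setminus\{i,j\}$. As $\rho_{d_1}\equiv1\bmod2$, a top term is $2^m$ times a scalar, modulo $2^{m+1}$. For $(i,j)=(b,a)$, that scalar is
\[
c(d)=\phi\big(p_a,(p_l)_{l\in T};\,y_{p_b}\big).
\]

Partition $\prod_{l\in Q}X_l$ into \emph{cells} according to the type of $d$ and the values mod $2^{m+1}$ of all terms in \eqref{eq:expand} that are not top terms. There are $O(2^mL^2)$ data here, each with at most $2^{4(m+2)}$ values, so there are at most $e^{L^3}$ cells. Each datum is independent of at least one variable prime; for the entries of the type, this holds because $m+2\ge3$. So every cell is a cylinder intersection.

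Proposition \ref{prop:compare} applies to any $d$ and $d'$ in one cell. It shows that the history is constant on the cell. If that history is $h$, it also gives
\[
B'_m(v,w)-B_m(v,w)=\Delta_{ba}\langle v_a,w_b\rangle+\Delta_{ab}\langle v_b,w_a\rangle ,
\]
where $\Delta_{ab}$ and $\Delta_{ba}=c(d')-c(d)$ are scalars mod $2$. On the class side, the right side is $\Delta_{ba}\beta(v,w)$. On the Selmer side, $f$ and $\tilde f$ are independent on $V_m$ because $\beta\neq0$, so we may take $v=w$ with $f(v)=\tilde f(v)=1$. Both pairings are alternating, so $\Delta_{ab}=\Delta_{ba}$. The difference is again $\Delta_{ba}\beta$.

Thus $\lambda(B_m(d))-c(d)$ is constant on each cell with history $h$. By Proposition \ref{prop:fox}, the sum of $(-1)^{\lambda(B_m(d))}$ over such a cell is at most $e^{-Y/L}\prod_{l\in Q}|X_l|$ in absolute value. Summing over the cells and over $d_1$ gives the bound $e^{L^3-Y/L}|X|\le e^{-\sqrt Y}|X|$.
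\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Sel} and \ref{thm:Cl}]
For each $n_1\ge0$, we have $R_N(n_1)\gg_{n_1}N$ for large $N$. This follows from Kane \cite[Theorem 3]{Kane} on the Selmer side and from Fouvry and Kl\"uners \cite{FK} on the class side. Under our hypotheses, each $P(n_{k+1}\,|\,n_k)$ is positive. By induction, Theorem \ref{thm:explicit} shows that $R_N(n_1,\dots,n_m)/N$ has positive lower limit. Dividing the estimate of that theorem by $R_N(n_1,\dots,n_m)$ gives both results.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:corank}]
The corank is at most $\rk_{m_0}(d)$, so \eqref{eq:absorb} gives the bound for squarefree integers. For the general case, sum this bound over the square factors $k^2\le\sqrt N$. Only $O(N^{3/4})$ integers up to $N$ have a larger square factor.
\end{proof}

It remains to prove the opening theorem. Take $E$ to be $y^2=x^3-x$. For squarefree $d\equiv1,2,3\pmod8$, the rank $\rk_1(d)$ is even, by Monsky's appendix to \cite{HB}. The pairings $B_k$ are alternating, so the corank is even as well. If $d$ is congruent, then $E^{(d)}$ has positive rank, so its corank is at least two and Corollary \ref{cor:corank} applies.

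\end{document}
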